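\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\bg}{\mathbf g}
\newcommand{\ol}{\overline}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Second moments for a single modulus]{Second moments and simultaneous non-vanishing of twisted $GL(2)$ $L$-series for a single modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula with error term $O(q^{-1/20+\epsilon})$ for the second moment of the $L$-series of two holomorphic newforms, twisted by the Dirichlet characters modulo $q$. It holds for every $q$ prime to the level, so the average over $q$ in the theorem of Hoffstein and Lee is not needed. The best earlier exponent was $1/90$, obtained by Blomer and Pascadi in level one. Simultaneous non-vanishing follows for every large conductor prime to the level. The main ingredient is an estimate for bilinear forms in Kloosterman sums with one bounded coefficient sequence. At square-root length it saves $q^{-1/15}$ for every modulus.
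\end{abstract}

\maketitle

\section{Introduction}

Let $f$ and $g$ be normalized holomorphic newforms of weights $k_f,k_g\ge2$, with a common level $N_0$ and a common nebentypus $\psi$. The level need not be square-free. Write
$$
f(z)=\sum_{m\ge1}A(m)m^{(k_f-1)/2}e^{2\pi imz},\qquad
g(z)=\sum_{m\ge1}B(m)m^{(k_g-1)/2}e^{2\pi imz}.
$$
For a character $\chi$ modulo $q$, primitive or not, let $L(s,f,\chi)$ be the continuation of $\sum A(m)\chi(m)m^{-s}$. Our subject is the moment
$$
S_{f,g}(q)=\frac1{\varphi(q)}\sum_{\chi\bmod q}L(1/2,f,\chi)\ol{L(1/2,g,\chi)},\qquad (q,N_0)=1 .
$$

For $f=g$, formulas with a logarithmic or smaller saving are due to Stefanicki \cite{St} and to Gao, Khan and Ricotta \cite{GKR}. Young \cite{Y} saved a power in the Eisenstein analog for prime $q$. Hoffstein and Lee \cite[Theorem 1.1]{HL} evaluated a smooth average of $S_{f,g}(q)$ over $|q-Q|\ll Q/y$, for square-free $N_0$. Their error term is $O(Q^{\theta-1/2+\epsilon}+yQ^{-1/2})$, where $\theta$ is an exponent toward the Ramanujan--Petersson conjecture. The average must therefore contain more than $Q^{1/2}$ moduli.

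Later work concerns the primitive characters of a single modulus. Blomer and Mili\'cevi\'c \cite{BM} saved a power for factorable $q$. For prime $q$, the error term $q^{-1/144+\epsilon}$ comes from \cite{BFKMM} and \cite{KMS}, and general levels are treated in \cite{BFKMMS}. For $N_0=1$, all moduli were reached independently by Pascadi \cite{P} and by Mili\'cevi\'c, Qin and Wu \cite{MQW}, the latter with exponent $1/216$. Blomer and Pascadi \cite{BP} then obtained $1/90$. They remark, without giving a value, that this can be improved for holomorphic forms. The results of \cite{MQW,BP} also cover Maass forms, which we do not consider.

Our formula is simplest when $N_0=1$, $q$ is prime, and $f\neq g$ have the same weight:
$$
S_{f,g}(q)=2D^{(1)}(1)+O(q^{-1/20+\epsilon}),\qquad\text{where}\quad
D^{(q)}(s)=\sum_{(m,q)=1}\frac{A(m)\ol{B(m)}}{m^s}.
$$
The general case needs some notation. Let $\eta=\varepsilon(f)\ol{\varepsilon(g)}$, where $\varepsilon(\cdot)$ is the root number. When $f=g$, write $D^{(q)}(s)=r_{-1}(q)/(s-1)+r_0(q)+\cdots$ and set
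$$
H_{f,f}(q)=2r_{-1}(q)\Big\{\log\frac{q\sqrt{N_0}}{2\pi}+\frac{\Gamma'}{\Gamma}\Big(\frac{k_f}2\Big)-\sum_{p\mid q}\frac{\log p}{p-1}\Big\}+2r_0(q).
$$
Let $E_{f,p}(z)=1-A(p)p^{-1/2}z+\psi(p)p^{-1}z^2$. When $f\ne g$, let $I_p$ be the mean of $E_{f,p}\ol{E_{g,p}}/(\ol{E_{f,p}}E_{g,p})$ on the circle $|z|=1$, and set
$$
H_{f,g}(q)=D^{(q)}(1)+\eta\,\ol{D^{(q)}(1)}\prod_{p^\alpha\|q}\Big(1+\frac{I_p-1}{\varphi(p^\alpha)}\Big).
$$
We derive these main terms directly and do not use the expressions in \cite{HL}.

\begin{thm}\label{main}
For every $q\ge1$ with $(q,N_0)=1$ and every $\epsilon>0$,
$$
S_{f,g}(q)=H_{f,g}(q)+O_{f,g,\epsilon}(q^{-1/20+\epsilon}).
$$
\end{thm}

This is deduced from a twisted formula for the $\varphi^*(q)$ primitive characters. Put
\begin{gather*}
\mathcal G(s)=\frac{\Gamma(s+k_f/2)\Gamma(s+k_g/2)}{(2\pi)^{2s}\Gamma(k_f/2)\Gamma(k_g/2)},\qquad
\mathcal D_{f,g}(s)=\sum_{\substack{\ell_1m=\ell_2n\\(mn,q)=1}}\frac{A(m)\ol{B(n)}}{(mn)^{1/2+s}}.
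\end{gather*}

\begin{thm}\label{twisted}
If $(q,N_0\ell_1\ell_2)=1$ and $\ell_1\ell_2\le q^{1/5}$, then
\begin{multline*}
\sums_{\chi\bmod q}L(1/2,f,\chi)\ol{L(1/2,g,\chi)}\chi(\ell_1)\ol{\chi(\ell_2)}\\
=\varphi^*(q)\Res_{s=0}\frac{\mathcal G(s)(N_0q^2)^s}{s}\big(\mathcal D_{f,g}(s)+\eta\mathcal D_{g,f}(s)\big)
+O_{f,g,\epsilon}\big((\ell_1\ell_2)^{3/4}q^{19/20+\epsilon}\big).
\end{multline*}
\end{thm}

For $N_0=\ell_1=\ell_2=1$ this is the holomorphic case of the moment theorem of \cite{BP}, with $1/20$ in place of $1/90$. The twist lets us prove non-vanishing with no condition on the root numbers. In \cite[Corollary 1.2]{HL} a suitable modulus is located only within an interval of length $X^{1/2+\epsilon}$ around $X$.

\begin{cor}\label{nonvan}
For every sufficiently large $q\not\equiv2\pmod4$ prime to $N_0$, there is a primitive $\chi$ modulo $q$ with $L(1/2,f,\chi)L(1/2,g,\chi)\ne0$.
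\end{cor}

Theorem \ref{main} saves a power in the Hoffstein--Lee average however short the interval is, although their error term is the smaller one for $y<Q^{9/20}$. They conjecture the error term $q^{\theta-1/2+\epsilon}$ for a single modulus. We do not reach this, and it remains open.

\subsection{Shifted sums, Kloosterman sums and an outline of the proof}

The off-diagonal part of the moment is a sum of $A(m)\ol{B(n)}$ over $m\equiv n\pmod q$, with $m\approx M\le N\approx n$ and $MN\ll q^2$.

When $N/M\le q^{4/5}$ we treat it as a shifted sum. In level one our bound is essentially that of \cite{BM}, and we use their idea of taking fourth moments to avoid $\theta$. We prove it in every level with Poincar\'e series on $PGL_2(\R)$, representing the sum by a product of two automorphic vectors as in \cite{BH}.

When $N/M>q^{4/5}$ the functional equation produces a bilinear form in Kloosterman sums. Following Shkredov \cite{Sh} and Pascadi \cite{P}, we view it as an average of M\"obius transformations of $\PP^1(\Z/q\Z)$. The papers \cite{P,BP} take a trace of a power of this operator. We instead apply three factors to the given vector and sort the resulting transformations by the image of $\infty$. Those with the same image dilate the frequencies of the vector by various units. The overlap of the dilates is a multiplicative energy of the kind studied by Banks and Shparlinski \cite{BS}. A fourth moment inequality then controls the sum over the images.

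The outcome is Theorem \ref{bilinear}, which saves $q^{-1/15}$ at length $\sqrt q$. The saving in \cite{BP} is $q^{-1/32}$, but there both sequences and both intervals are arbitrary.

\subsection{A roadmap}
Section \ref{s:review} lists the facts that we quote. Section \ref{s:reduce} extracts the main term, and Section \ref{s:sieve} removes a coprimality condition from the remaining shifted sums. These are estimated in Section \ref{s:shift}. Section \ref{s:kloost} treats the bilinear forms. The proofs are completed in Section \ref{s:end}.

\section{A review of some standard facts}\label{s:review}

We write $e(x)=e^{2\pi ix}$ and $e_q(x)=e(x/q)$. A star restricts a sum to units or to primitive characters. The notation $U\lesssim V$ means $U\ll_\epsilon q^\epsilon V$ for every $\epsilon>0$. Constants may depend on $f$ and $g$. Our general reference is \cite{IK}.

By Deligne's theorem, $|A(m)|$ and $|B(m)|$ are at most the number of divisors of $m$. For $\chi$ primitive modulo $q$ with $(q,N_0)=1$, the entire function
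$$
\Lambda(s)=(q\sqrt{N_0}/2\pi)^s\,\Gamma\big(s+\tfrac{k_f-1}2\big)L(s,f,\chi)
$$
satisfies
\begin{equation}\label{fe}
\Lambda(s)=\varepsilon(f,\chi)\ol{\Lambda(1-\bar s)},\qquad
\varepsilon(f,\chi)=\varepsilon(f)\psi(q)\chi(N_0)\tau(\chi)^2/q,
\end{equation}
where $\tau(\chi)$ is the Gauss sum. For $(mn,q)=1$,
\begin{equation}\label{orth}
\sums_{\chi\bmod q}\chi(m)\ol{\chi(n)}=\sum_{d\mid(q,m-n)}\mu(q/d)\varphi(d).
\end{equation}

For $p\nmid N_0$,
\begin{equation}\label{RS}
\sum_{j\ge0}A(p^j)\ol{B(p^j)}z^j=(1-z^2)\prod_{i=1}^4(1-\gamma_iz)^{-1},\qquad|\gamma_i|=1 .
\end{equation}
By Rankin--Selberg theory, $D^{(1)}(s)$ is holomorphic and of polynomial growth in $\Re s\ge3/5$, apart from a simple pole at $1$ when $f=g$. When $f\neq g$, we have $D^{(1)}(1)\ne0$, and the prime number theorem for these convolutions gives
\begin{equation}\label{pnt}
\sum_{p\le x}|A(p)-B(p)|^2\log p\sim2x .
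\end{equation}

Weil's bound for Kloosterman sums is $S(m,n;c)\ll c^{1/2+\epsilon}(m,n,c)^{1/2}$. Let $q=p^\alpha$ with $\alpha\ge2$, and with $\alpha\ge6$ if $p=2$. For $p\nmid mn$,
\begin{equation}\label{salie}
S(m,n;q)=\sqrt q\sum_{r^2\equiv mn\ (q)}\vartheta(r)e_q(2r),\qquad|\vartheta(r)|\le1 .
\end{equation}
Here $\vartheta(r)$ is a constant multiple of the Jacobi symbol $(\frac rq)$ for odd $p$, and depends only on $q$ and $r\bmod8$ for $p=2$. See \cite[Chapter 12]{IK} and \cite[\S3.1]{MQW}.

Finally, we use a consequence of Minkowski's second theorem, which we call the \emph{lattice bound}. If a symmetric convex set of area $U$ contains two independent points of a plane lattice of covolume $V$, then it contains $O(U/V)$ points of that lattice.

\section{Relating the twisted moment to shifted sums}\label{s:reduce}

Let $q,\ell_1,\ell_2$ be as in Theorem \ref{twisted}, and put $C=N_0q^2$. Define
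$$
W_f(y)=\frac{(2\pi y)^{k_f/2}e^{-2\pi y}}{\Gamma(k_f/2)},\qquad
L_f(M,\chi)=\sum_m\frac{A(m)\chi(m)}{\sqrt m}W_f\Big(\frac mM\Big).
$$
For primitive $\chi$, Mellin inversion and \eqref{fe} give
\begin{equation}\label{reflect}
L(1/2,f,\chi)=\int_0^\infty L_f(M,\chi)\frac{dM}M,\qquad
L_f(M,\chi)=\varepsilon(f,\chi)\ol{L_f(C/M,\chi)}.
\end{equation}
Since $\varepsilon(f,\chi)\ol{\varepsilon(g,\chi)}=\eta$, the product $L(1/2,f,\chi)\ol{L(1/2,g,\chi)}$ equals
$$
\iint_{MN\le C}\Big(L_f(M,\chi)\ol{L_g(N,\chi)}+\eta L_g(M,\chi)\ol{L_f(N,\chi)}\Big)\frac{dM\,dN}{MN}.
$$
Multiply by $\chi(\ell_1)\ol{\chi(\ell_2)}$ and apply \eqref{orth}. The terms $\ell_1m=\ell_2n$ contribute
$$
\frac{\varphi^*(q)}{2\pi i}\int_{(2)}\mathcal G(s)C^s\big(\mathcal D_{f,g}(s)+\eta\mathcal D_{g,f}(s)\big)\frac{ds}s .
$$
The series $\mathcal D_{f,g}(s)$ is $D^{(1)}(1+2s)$ times a product over $p\mid q\ell_1\ell_2$. This product is holomorphic and $\lesssim1$ in $\Re s\ge-1/5$. Moving to $\Re s=-1/5$ gives the main term of Theorem \ref{twisted}, with an error $\lesssim q^{3/5}$.

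For the other terms, define the complete shifted sum
$$
Z(d;\ell_1,\ell_2;M,N)=\sum_{\substack{\ell_1m\equiv\ell_2n\ (d)\\ \ell_1m\ne\ell_2n}}\frac{A(m)\ol{B(n)}}{\sqrt{mn}}W_f\Big(\frac mM\Big)W_g\Big(\frac nN\Big).
$$
Let $Z^{(q)}$ be the same sum restricted to $(mn,q)=1$, and put
\begin{equation}\label{Bdef}
\mathcal B(M,N)=\sum_{d\mid q}\mu(q/d)\varphi(d)Z^{(q)}(d;\ell_1,\ell_2;M,N).
\end{equation}
The region $\min(M,N)<1/q$ is negligible by exponential decay, and the rest has measure $O(\log^22q)$. Interchanging $(f,\ell_1,M)$ with $(g,\ell_2,N)$ conjugates $\mathcal B$. Theorem \ref{twisted} will therefore follow once we show, for all $f,g$, that
\begin{equation}\label{goal}
\mathcal B(M,N)\lesssim(\ell_1\ell_2)^{3/4}q^{19/20}\qquad(1/q\le M\le N,\ MN\le C).
\end{equation}

\section{Sieving out the coprimality condition}\label{s:sieve}

As in \cite[\S4]{HL}, the Hecke relations express $Z^{(q)}$ through complete sums. We arrange in addition that the new twists are prime to the new modulus.

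\begin{prop}\label{sieve}
For $d\mid q$,
$$
Z^{(q)}(d;\ell_1,\ell_2;M,N)=\sum_{r,u,v}\frac{c(r,u,v)}{r\sqrt{uv}}\,
Z\Big(\frac d{(d,r)};\ell_1u,\ell_2v;\frac M{ru},\frac N{rv}\Big),
$$
where $ru$ and $rv$ divide $q^3$, $(uv,d/(d,r))=1$, and $\sum|c(r,u,v)|\lesssim1$.
\end{prop}

\begin{proof}
Let $p\mid q$ and $p^\alpha\|d$, with $\alpha\ge0$. Put $a_i=A(p^i)$ and $b_j=\ol{B(p^j)}$, both zero for negative indices. If $\ell_1m\equiv\ell_2n\pmod d$, the valuations $i,j$ of $m,n$ at $p$ satisfy $i=j<\alpha$ or $i,j\ge\alpha$. We claim that for such pairs
\begin{equation}\label{local}
\mathbf 1_{i=j=0}=\sum_{0\le s,t\le\alpha+2}c_{s,t}\,a_{i-s}b_{j-t},
\end{equation}
where $c_{s,t}\ll(\alpha+1)^3$, and $c_{s,t}=0$ unless $s=t$ or $s,t\ge\alpha$.

For $s<\alpha$, let $c_{s,s}$ be the coefficient of $z^s$ in the reciprocal of \eqref{RS}. These numbers are bounded, and they give \eqref{local} for $i=j<\alpha$. Put
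$$
\Theta(i,j)=\mathbf 1_{i=j=0}-\sum_{s<\alpha}c_{s,s}a_{i-s}b_{j-s},
$$
and define the remaining coefficients by
$$
\sum_{s,t\ge\alpha}c_{s,t}z^sw^t=(1-a_1z+\psi(p)z^2)(1-b_1w+\ol{\psi(p)}w^2)\sum_{i,j\ge\alpha}\Theta(i,j)z^iw^j .
$$
This gives \eqref{local} for $i,j\ge\alpha$. By the Hecke recursion, the right side is a polynomial of degree at most $\alpha+2$ in each variable. Deligne's bound shows that its coefficients are $O((\alpha+1)^3)$.

Now multiply \eqref{local} over $p\mid q$. Writing $\prod p^s=ru$ and $\prod p^t=rv$ with $(u,v)=1$ gives the proposition.
\end{proof}

\section{Shifted sums and Poincar\'e series}\label{s:shift}

In this section $d,\ell_1,\ell_2,M^{\pm1},N^{\pm1}$ are bounded by a fixed power of $q$. Put
$$
L=\ell_1\ell_2,\qquad R=\max\Big(\frac{\ell_1M}{\ell_2N},\frac{\ell_2N}{\ell_1M}\Big).
$$
We shall prove the following.

\begin{prop}\label{shift}
If $(d,N_0L)=1$, then
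\begin{equation}\label{shiftbound}
Z(d;\ell_1,\ell_2;M,N)\lesssim(L/d)^{1/2}R^{1/4}(R+d)^{1/4}(1+MN/d^2)^{1/4}.
\end{equation}
If $d\mid q$ and $(q,N_0L)=1$, the same bound holds for $Z^{(q)}$.
\end{prop}

The second statement follows from the first and Proposition \ref{sieve}. Indeed, in each term there $R$ is unchanged, $L$ becomes $Luv$, $MN$ becomes $MN/(r^2uv)$, and the new modulus lies between $d/r$ and $d$.

\subsection{Properties of Poincar\'e series}

Let $n(x)=\sm1x01$, $a(y)=\sm y001$ and $\bar n(t)=\sm10t1$. On $PGL_2^+(\R)$ we use the coordinates $\bg=n(x)a(y)\bar n(t)$, valid off a null set, and the Haar measure $y^{-2}dx\,dy\,dt$. A matrix $\gamma$ of determinant one with bottom row $(c,c')$ acts on the left by
\begin{equation}\label{action}
(x,y,t)\longmapsto\Big(\gamma x,\ \frac y{(cx+c')^2},\ t+\frac{cy}{cx+c'}\Big).
\end{equation}
Let $\Gamma$ be the image of $\Gamma_0(N_0L)$. Norms are taken on $\Gamma\backslash PGL_2^+(\R)$, which has volume $\lesssim L$.

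Fix a sign $\pm$, a number $\xi$ with $q^{-O(1)}\le\xi\lesssim1$, and $V\ge1$. Let $\Psi(v,t)\ll1$ be supported on $v\asymp\xi$, $|t|\le1/R$, with $v\partial_v\Psi\ll V$ and $\partial_t\Psi\ll VR$. For $r\ge1$ put
$$
p_r(\bg)=\sqrt r\,R\,y\,\Psi(ry,t)e(\pm rx),\qquad
P_r(\bg)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}p_r(\gamma\bg).
$$
The $p_r$ are orthogonal on $\Gamma_\infty\backslash PGL_2^+(\R)$, with squared norms $O(\xi R)$.

For $(n,N_0L)=1$, the Hecke operators
$$
T_nF(\bg)=n^{-1/2}\sum_{ij=n}\ \sum_{b\bmod j}F\big(\sm ib0j\bg\big)
$$
are self-adjoint and satisfy $T_mT_n=\sum_{j\mid(m,n)}T_{mn/j^2}$. They commute with the formation of Poincar\'e series. Applying the definition to $p_r$ therefore gives
\begin{equation}\label{hecke}
T_nP_r=\sum_{j\mid(n,r)}P_{nr/j^2}.
\end{equation}

\begin{lem}\label{poinc}
For $r,U\le q^{O(1)}$ and complex numbers $c_r$,
$$
\Big\|\sum_{r\le U}c_rP_r\Big\|^2\lesssim\Big(R+\frac UL\Big)\sum_{r\le U}|c_r|^2,
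\qquad\|P_r\|^2\lesssim R+V\sqrt r .
$$
\end{lem}

\begin{proof}
For the first bound we may assume $r\asymp U$. Normalize $\bg$ to have determinant one. If $\gamma\bg$ is in the support of some $p_r$, its bottom row $\pm y^{-1/2}(t,1)$ lies in a fixed symmetric rectangle of area $O(U/(\xi R))$. Distinct cosets $\Gamma_\infty\gamma$ give non-proportional points of a lattice of covolume $N_0L$. By the lattice bound, $O(1+U/(\xi RL))$ cosets contribute. Cauchy's inequality and unfolding give the claim.

For the second bound, unfold and use \eqref{action} with $u=cx+c'$. This gives
$$
\|P_r\|^2=O(\xi R)+\sum_{c>0,\ N_0L\mid c}S(r,r;c)I(c),
$$
where
$$
I(c)=\frac{rR^2}c\iiint\Psi\Big(\frac{ry}{u^2},t+\frac{cy}u\Big)\ol{\Psi(ry,t)}\,
e\Big(\mp\frac rc\Big(u+\frac1u\Big)\Big)\frac{du}{u^2}\,dy\,dt .
$$
The support forces $|u|\asymp1$ and $c\ll r/(\xi R)$. By the second derivative test the $u$-integral is $O(V\sqrt{c/r})$, so $I(c)\ll V\xi R/\sqrt{cr}$. Summing over $c$ with Weil's bound gives $\lesssim V\sqrt r$.
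\end{proof}

\subsection{Proof of Proposition \ref{shift}}

By symmetry assume $Y:=\ell_2N\ge\ell_1M$, so that $Y^2=RLMN$. Let $\phi_f$ be the usual lift of $f$ to $GL_2^+(\R)$, invariant under positive scalars and scaled so that
$$
\phi_f(n(x)a(y))=\sum_mA(m)m^{-1/2}W_f(my)e(mx).
$$
Since $f$ is cuspidal, $\phi_f$ and all its right derivatives are bounded. The function
$$
\Phi(\bg)=\phi_f\big(a(\ell_1)\bg a(R)\big)\ol{\phi_g\big(a(\ell_2)\bg\big)}
$$
is left $\Gamma$-invariant, because $f$ and $g$ have the same nebentypus. If $\widehat\Phi(r;y,t)$ denotes its $r$th Fourier coefficient in $x$, then
$$
Z(d;\ell_1,\ell_2;M,N)=\sum_{h\ne0}\widehat\Phi(dh;1/Y,0).
$$
Terms with $|h|>q^\epsilon Y/d$ are negligible. It suffices to treat the frequencies $\pm dh$ with a fixed sign and $H\le h<2H$, where $1\le H\lesssim Y/d$. Put $\xi=dH/Y$.

Cutting off a fundamental solution of $(d/du)^6$ gives $C^4$ functions $\kappa_0,\kappa_1$, supported in $[-1,1]$, such that $F(0)=\int\kappa_0F+\int\kappa_1F^{(6)}$ for all smooth $F$. Apply this along $a(e^u)$ and then along $\bar n(u/R)$. We obtain
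$$
\widehat\Phi(r;1/Y,0)=\sum_{i,j\in\{0,1\}}\iint\kappa_i(\log Yy)\kappa_j(Rt)\,\widehat\Phi_{ij}(r;y,t)\,\frac{dy}y\,R\,dt,
$$
where the $\Phi_{ij}$ are the corresponding right derivatives of $\Phi$. They are $\Gamma$-invariant. They are also $O(1)$, since $\bar n(u/R)a(R)=a(R)\bar n(u)$. Hence $\|\Phi_{ij}\|\lesssim L^{1/2}$.

Fix a smooth $\kappa$, compactly supported in $(0,\infty)$ and equal to $1$ on $[1/3,6]$. Then
$$
\kappa_i(\log Yy)=\kappa(dhy/\xi)\int_\R\tilde\kappa_i(\omega)(dhy)^{i\omega}(Y/dh)^{i\omega}d\omega,
\qquad\tilde\kappa_i(\omega)\ll(1+|\omega|)^{-4}.
$$
Take $\ol{\Psi(v,t)}=v^{i\omega}\kappa(v/\xi)\kappa_j(Rt)$ and $V=1+|\omega|$. By unfolding, our sum is a sum of four integrals
$$
\int\tilde\kappa_i(\omega)\Big\langle\Phi_{ij},\sum_{H\le h<2H}\frac{b_h}{\sqrt{dh}}P_{dh}\Big\rangle d\omega,\qquad|b_h|=1.
$$
Since $H^2/L\lesssim RMN/d^2$, it is enough to prove that for any $|b_h|\le1$,
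\begin{equation}\label{need}
\Big\|\sum_{h<2H}b_hh^{-1/2}P_{dh}\Big\|\lesssim V^{1/4}(R+d)^{1/4}(R+H^2/L)^{1/4}.
\end{equation}

Write $h=h_0h_1h_2$, where $h_0\mid(N_0L)^\infty$, $h_1\mid d^\infty$ and $(h_2,dN_0L)=1$. Fix $h_0,h_1$, and put
$$
T=T_{dh_1},\qquad\mathcal Z=\sum_{h_2}b_{h_0h_1h_2}h_2^{-1/2}T_{h_2}.
$$
By \eqref{hecke}, the corresponding terms add up to $(h_0h_1)^{-1/2}T\mathcal ZP_{h_0}$. The operators commute, so
$$
\|T\mathcal ZP_{h_0}\|^2=\langle\mathcal Z^*\mathcal ZP_{h_0},T^2P_{h_0}\rangle\le\|\mathcal Z^*\mathcal ZP_{h_0}\|\,\|T^2P_{h_0}\| .
$$
Here $T^2P_{h_0}=\sum_{j\mid dh_1}P_{j^2h_0}$, while $\mathcal Z^*\mathcal ZP_{h_0}=\sum_{nh_0\le4H^2}c_nP_{nh_0}$ with $c_n\lesssim n^{-1/2}$. Lemma \ref{poinc} gives
$$
\|T^2P_{h_0}\|^2\lesssim Vh_0h_1(R+d),\qquad\|\mathcal Z^*\mathcal ZP_{h_0}\|^2\lesssim R+H^2/L .
$$
As $\sum(h_0h_1)^{-1/4}\lesssim1$, this proves \eqref{need} and the proposition. \qed

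\section{Bilinear forms in Kloosterman sums}\label{s:kloost}

The main estimate of the paper is the following.

\begin{thm}\label{bilinear}
Let $q\ge1$, $(a,q)=1$, $1\le M,N\le q$ and $K=MN+q$. Let $(\alpha_m)$ and $(\beta_n)$ be supported on the integers prime to $q$ in $[1,M]$ and $[1,N]$ respectively. Then
\begin{multline*}
\sum_{m,n}\alpha_m\beta_nS(am,n;q)\lesssim qM^{1/2}\|\alpha\|_\infty\|\beta\|_2\\
\times\Big\{\Big(\frac{K^2}{q^3}\Big)^{1/12}+\Big(\frac K{q^2}\Big)^{1/15}+\Big(\frac Mq\Big)^{1/6}+\Big(\frac Nq\Big)^{1/3}+\frac{M^{1/2}N}q\Big\}.
\end{multline*}
\end{thm}

We set up notation, prove three lemmas, and then combine them.

\subsection{Functions on the projective line}

Let $\PP=\PP^1(\Z/q\Z)$ and $\infty=[1:0]$. We identify $z\in\Z/q\Z$ with the \emph{affine} point $[z:1]$. If $q$ is odd, let $\PP'=\PP$. If $q$ is even, let $\PP'$ be the set of points with odd second coordinate.

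The group $GL_2(\Z/q\Z)$ acts unitarily on $\ell^2(\PP)$ by $\rho(\gamma)F=F\circ\gamma^{-1}$. For a unit $m$, let $\phi_m(z)=q^{-1/2}e_q(mz)$ at affine points, and $\phi_m=0$ elsewhere. With $w=\sm0{-a}10$, the operator $\rho(w)$ is a self-adjoint involution, and
\begin{equation}\label{kl}
\langle\rho(w)\phi_m,\phi_n\rangle=S(am,n;q)/q .
\end{equation}
Each non-affine point is fixed by $n(q/p)$ for some $p\mid q$. It follows that the orthogonal projection onto the span of the $\phi_m$ is
$$
\Pi=\prod_{p\mid q}\Big(1-\frac1p\sum_{j\bmod p}\rho\big(n(jq/p)\big)\Big)
=\sum_{r\mid q}\frac{\mu(r)}r\sum_{j\bmod r}\rho\big(n(jq/r)\big).
$$

For each $x\in\PP$ choose $\gamma_x$ with $\gamma_x\infty=x$. For units $\nu$ put
$$
\widehat F(x,\nu)=\langle F,\rho(\gamma_x)\phi_\nu\rangle,\qquad\text{so that}\qquad\sums_\nu|\widehat F(x,\nu)|^2\le\|F\|^2 .
$$
If $\gamma\infty=x$, then $\gamma_x^{-1}\gamma$ has the form $z\mapsto\bar uz+t$. We call $(x,u)$ the \emph{label} of $\gamma$. In this situation $\rho(\gamma)\phi_m$ is a unimodular multiple of $\rho(\gamma_x)\phi_{um}$.

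\subsection{A fourth moment inequality}

For prime powers, the next lemma rests on the classical $L^4$ argument for the parabola.

\begin{lem}\label{fourth}
If $F=\sum c_n\phi_n$, with $c$ supported on units $|n|\le2N$, then
$$
\sum_{x\in\PP'}\ \sums_{\nu\bmod q}|\widehat F(x,\nu)|^4\lesssim\|c\|_2^4+\frac{N^2}q\|c\|_4^4 .
$$
\end{lem}

\begin{proof}
On matrices $Y$ indexed by pairs of units, consider the form
$$
\mathcal Q_q(Y)=\sum_{x\in\PP'}\sums_\nu\Big|\sum_{n,n'}Y_{n,n'}\widehat\phi_n(x,\nu)\ol{\widehat\phi_{n'}(x,\nu)}\Big|^2 .
$$
It is independent of the choice of the $\gamma_x$. For a monomial $Y_{n_1,n_1'}\ol{Y_{n_2,n_2'}}$, write $\Delta=n_1-n_1'$ and $\Delta'=n_1-n_2$.

\smallskip\noindent\emph{Claim.} For $q=p^\alpha$, the form $\mathcal Q_q$ is majorized by a Hermitian form whose coefficients are $O((\alpha+1)(\Delta\Delta',q)/q)$ and vanish unless $n_2-n_2'\equiv\Delta$.

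\smallskip
Assume the claim. By the Chinese remainder theorem, $\mathcal Q_q$ is the tensor product of the local forms, up to multiplying the indices by units. Inequalities between positive semidefinite forms are preserved by tensor products. Taking $Y_{n,n'}=c_n\ol{c_{n'}}$, we find that the sum in the lemma is
$$
\lesssim\sum_{|\Delta|,|\Delta'|\le4N}\frac{(\Delta\Delta',q)}q\sum_{n\bmod q}|c_nc_{n-\Delta}c_{n-\Delta'}c_{n-\Delta-\Delta'}| .
$$
The terms with $\Delta=0$ or $\Delta'=0$ give $O(\|c\|_2^4)$. In the others the inner sum is at most $\|c\|_4^4$, and $\sum(\Delta,q)(\Delta',q)\lesssim N^2$. This proves the lemma.

We turn to the claim. The form $\mathcal Q_q$ is invariant under $Y_{n,n'}\mapsto e_q((n-n')t)Y_{n,n'}$, because $n(t)$ permutes $\PP'$. Averaging a majorant over $t$ therefore gives the vanishing condition, and only the size of the coefficients needs proof. The case $q\mid32$ is trivial.

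For affine $x$ take $\gamma_xz=x-1/z$, so that $\widehat\phi_n(x,\nu)=e_q(nx)S(n,\nu;q)/q$.

\smallskip\noindent\emph{Odd primes $q=p$.} The point $\infty$ contributes at most $\sum|Y_{n,n'}|^2$. The affine points contribute
\begin{equation}\label{affp}
p^{-3}\sum_\Delta\sums_\nu\Big|\sum_ny_nS(n,\nu;p)S(n',\nu;p)\Big|^2
\le p^{-2}\sum_\Delta\sum_{t\bmod p}\Big|\sum_ny_nU_n(t)\Big|^2 .
\end{equation}
Here $n'=n-\Delta$, $y_n=Y_{n,n'}$ and $U_n(t)=\sum^*_{z-z'=t}e_p(n\bar z-n'\bar z')$, and we used Parseval's identity in $\nu$.

We have $U_n(0)=p\mathbf 1_{\Delta=0}-1$. For $t\ne0$, put $z'=\omega z$ with $\omega\ne0,1$. The phase becomes $\bar ts$, where $s=n+n'-n\omega-n'\bar\omega$. As an equation in $\omega$, this has discriminant $(s+\Delta)^2-4sn$. Hence
$$
U_n(t)=-1+\sum_{s\bmod p}\Big(\frac{(s+\Delta)^2-4sn}p\Big)e_p(\bar ts).
$$
The map $s\mapsto(s+\Delta)^2/4s$ is at most two-to-one on $s\neq0$, and convolution with the Legendre symbol has norm $\sqrt p$. Since also $|\sum y_n|^2\le p\|y\|^2$, we get
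$$
\sum_{s\bmod p}\Big|\sum_ny_n\Big(\frac{(s+\Delta)^2-4sn}p\Big)\Big|^2\le3p\|y\|^2 .
$$
By Parseval's identity in $\bar t$, the right side of \eqref{affp} is $O(\sum|Y_{n,n'}|^2+|\sum Y_{n,n}|^2)$. The first of these forms is supported on $\Delta'=0$ and the second on $\Delta=0$, as required.

\smallskip\noindent\emph{Higher prime powers, affine points.} Write $\nu=\xi\lambda^2$, where $\xi$ represents one of at most four square classes. In \eqref{salie} put $r=\xi\lambda b$. Then
$$
\widehat\phi_n(x,\nu)=q^{-1/2}\sum_{\xi b^2\equiv n}\vartheta(\xi\lambda b)\,e_q\big(\xi(xb^2+2\lambda b)\big).
$$
Split the $\lambda$ into at most four classes, on each of which $\vartheta(\xi\lambda b)$ depends only on $b$. By positivity, extend $\lambda$ to all residues. Summing over $x$ and $\lambda$ gives a form with bounded coefficients, supported on
$$
2(b_1-b_1')\equiv2(b_2-b_2'),\qquad b_1^2-b_1'^2\equiv b_2^2-b_2'^2\pmod q .
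$$
With $\delta=b_1-b_1'$ these imply $\delta(2b_1-\delta)\equiv\delta(2b_2-\delta)$, also for $p=2$. Thus $2\delta(b_1-b_2)\equiv0$. It follows that $\Delta\Delta'\equiv0$; for $p=2$ we use that $b_1+b_2$ is even.

\smallskip\noindent\emph{Higher prime powers, non-affine points.} Here $p$ is odd and $x=[1:t]$ with $p\mid t$. Take $\gamma_xz=z/(1+tz)$. With $\nu=\xi\lambda^2$, we assert that
\begin{equation}\label{gauss}
\widehat\phi_n(x,\nu)=\frac1q\sum_{z\bmod q}e_q\Big(\frac{nz}{1+tz}-\nu z\Big)
=\frac1q\sum_{\xi b^2\equiv n}\ \sum_{\zeta\bmod q}e_q\big(\xi\zeta(2(b-\lambda)-t\zeta)\big).
\end{equation}
A shift by $q/p$ shows that the $z$-sum vanishes unless $n\equiv\nu\pmod p$. Likewise the $\zeta$-sum vanishes unless $b\equiv\lambda\pmod p$. In the remaining case, let $v\equiv1\pmod p$ be the square root of $1+tz$, and put
$$
\zeta=z\,\frac{b/v+\lambda}{1+v}.
$$
This is a polynomial in $z$ that is congruent to $\lambda z$ modulo $p$, so it permutes the residues modulo $q$. Also $2(b-\lambda)-t\zeta=(1+v)(b/v-\lambda)$, so the two phases agree. This proves \eqref{gauss}.

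Insert \eqref{gauss}, extend $t$ and $\lambda$ to all residues, and sum over them. The four $\zeta$-variables must then be $\zeta,\ \zeta+s,\ \zeta+s',\ \zeta+s+s'$ with $ss'\equiv0$. The sum over $\zeta$ forces $b_1-b_1'\equiv b_2-b_2'=:\delta$. With $\delta'=b_1-b_2$, the resulting coefficient is
$$
\frac1q\sum_{ss'\equiv0\ (q)}e_q\big(-2\xi(s\delta'+s'\delta)\big)=\sum_{j\mid(\delta,q)}\frac jq\,S(\delta',0;q/j).
$$
Each term is at most $(j\delta',q)/q\le(\Delta\Delta',q)/q$ in absolute value. This completes the proof of the claim.
\end{proof}

\subsection{Multiplicative energy}

The next lemma is a weighted form, for arbitrary moduli, of an estimate of Banks and Shparlinski \cite{BS}. The squaring step goes back to Heath-Brown \cite{HB}.

\begin{lem}\label{energy}
Let $\pi\ge0$ be a function on the units modulo $q$, and put $s_i=\sum_u\pi(u)^i$. Define
$$
J(X)=\sum_{u,u'}\pi(u)\pi(u')\,\#\{1\le m,m'\le X:\ (mm',q)=1,\ um\equiv u'm'\ (q)\}.
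$$
Then, for $X\ge1$,
$$
J(X)\lesssim X^2s_1^2/q+Xs_2+Xs_1^{3/2}s_2^{1/4}q^{-1/4}.
$$
\end{lem}

\begin{proof}
Let $\lambda(u,u')$ be the least value of $\max(m,m')$ among the positive solutions prime to $q$. Put $Y=\sum\pi(u)\pi(u')/\lambda(u,u')$.

The solutions lie in a lattice of covolume $q$. If those counted in $J(X)$ are all proportional, they are multiples of one solution, because their common factors are units. Otherwise the lattice bound applies. Hence
\begin{equation}\label{Jup}
J(X)\ll X^2s_1^2/q+XY .
\end{equation}

Let $1\le U\le q$. For $x\ge1$ there are $\gtrsim x$ integers in $[1,x]$ prime to $q$. Counting the multiples of a least solution therefore gives
$$
Y\lesssim J(U)/U+s_1^2/U .
$$
On the other hand,
$$
J(U)=\frac1{\varphi(q)}\sum_{\chi\bmod q}\Big|\sum_u\pi(u)\chi(u)\Big|^2\Big|\sum_{m\le U}\chi(m)\Big|^2 .
$$
Cauchy's inequality and the divisor bound give $J(U)^2\lesssim s_2J(U^2)$. By \eqref{Jup},
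$$
Y\lesssim Us_1(s_2/q)^{1/2}+(s_2Y)^{1/2}+s_1^2/U .
$$
Choose $U=(qs_1^2/s_2)^{1/4}$. Then $Y\lesssim s_2+s_1^{3/2}s_2^{1/4}q^{-1/4}$, and \eqref{Jup} finishes the proof.
\end{proof}

\subsection{Words of length three}

Assume from now on that $M,N<q/8$, and put $H_1=q^{1+\epsilon}/M$ and $H_2=q^{1+\epsilon}/N$. Fix $r\mid q$. Choose, independently and uniformly, integers $|h|,|h_3|\le H_2$, an even integer $|h_2|\le H_1$, and $j\bmod r$. Set
\begin{equation}\label{word}
h_1=h+jq/r,\qquad\gamma=n(h_3)\,w\,n(h_2)\,w\,n(h_1)\,w .
\end{equation}
Let $\pi(x,u)$ be the probability that $hh_2\ne0$ and $\gamma$ has label $(x,u)$. A count related to the next one occurs in \cite{BP}.

\begin{lem}\label{collide}
The function $\pi$ is supported on $x\in\PP'$, and
$$
\sigma:=\sum_{x,u}\pi(x,u)^2\lesssim NK/q^3 .
$$
\end{lem}

\begin{proof}
The first column of $\gamma$ is $(h_3c-ah_1,\,c)$, where $c=h_1h_2-a$. If $q$ is even then $c$ is odd, which proves the first statement.

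Since $\det\gamma=a^3$ is fixed, this column determines the label. The label determines the column up to a square root of $1$, and there are $\lesssim1$ of these. It therefore suffices to bound the probability that two independent samples have the same first column. Throughout, we count only samples with $hh_2\ne0$.

Fix a residue $c_0$. If $(h_2,r)=t$, then $c\equiv c_0$ requires $hh_2\equiv c_0+a\pmod{qt/r}$. In that case it holds for a proportion $t/r$ of the $j$. By the divisor bound, the probability that $c\equiv c_0$ is
$$
\lesssim\sum_{t\mid r}\frac t{rH_1H_2}\Big(1+\frac{H_1H_2r}{qt}\Big)\lesssim\frac K{q^2}.
$$
In particular, the expectation of $(c,q)/q$ is $\lesssim K/q^2$.

Suppose the two samples have the same $c$. Equality of the top entries then fixes the second $h_3$ modulo $q/(c,q)$, which has probability $O(N/q+(c,q)/q)$. The total is $\lesssim(K/q^2)(N/q+K/q^2)\ll NK/q^3$.
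\end{proof}

\subsection{Proof of Theorem \ref{bilinear}}

By \eqref{kl} the bilinear form is at most $q\|\alpha\|_2\|\beta\|_2$, so the assumption $M,N<q/8$ is harmless. We also assume $\|\alpha\|_\infty=1$.

Fix a smooth even function $0\le\Omega\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$
Q_1=\frac{2M}q\sum_{h\in2\Z}\widehat\Omega\Big(\frac{hM}q\Big)\rho(n(h)),\qquad
Q_2=\frac Nq\sum_{h\in\Z}\widehat\Omega\Big(\frac{hN}q\Big)\rho(n(h)).
$$
Consider the space on which $n(h)$ acts by $e_q(-mh)$. By Poisson summation, $Q_1$ and $Q_2$ act there by
$$
\sum_l\Omega\Big(\frac{m+lq/2}M\Big)\qquad\text{and}\qquad\sum_l\Omega\Big(\frac{m+lq}N\Big).
$$
Each sum has at most one nonzero term. Thus the $Q_i$ are self-adjoint, and $Q_i^2$ is given by the same formula with $\Omega^2$ in place of $\Omega$.

Define
$$
G=M^{-1/2}\sum_m\alpha_m\phi_m,\qquad\mathcal K=\Pi Q_2\rho(w)Q_1,\qquad F=\mathcal KG,\qquad E=\|F\|.
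$$
Then $\|G\|\le1$ and $Q_1G=G$. By \eqref{kl}, $F=\sum^*_{|n|\le2N}c_n\phi_n$, where
$$
c_n=\frac{\Omega(n/N)}{qM^{1/2}}\sum_m\alpha_mS(am,n;q)\lesssim(M/q)^{1/2}.
$$
The bilinear form is at most $qM^{1/2}\|\beta\|_2E$, so we must bound $E$. We may assume $E\ge M^{1/2}N/q$. Put $\kappa_x=\sum^*_\nu|\widehat F(x,\nu)|^4$. Lemma \ref{fourth} then gives
\begin{equation}\label{kappa}
\sum_{x\in\PP'}\kappa_x\lesssim E^4+\frac{N^2}q\cdot\frac MqE^2\ll E^4 .
\end{equation}

Since $E^2=\langle\mathcal K^*\mathcal KG,G\rangle\le\|\mathcal K^*\mathcal KG\|$, we have
$$
E^4\le\langle\mathcal K\mathcal K^*\mathcal KG,F\rangle
=\big\langle Q_2\,\rho(w)\,Q_1^2\,\rho(w)\,Q_2^2\Pi\,\rho(w)G,\ F\big\rangle .
$$
Expand the operators, and truncate the sums at $H_1$ and $H_2$ with negligible error. For some $r\mid q$, the right side is $\lesssim$ the expectation of $|\langle\rho(\gamma)G,F\rangle|$, with $\gamma$ as in \eqref{word}. The event $hh_2=0$ has probability $O((M+N)/q)$. Hence
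\begin{equation}\label{chain}
E^4\lesssim\frac{M+N}qE+\sum_{x\in\PP'}\Sigma_x,\qquad
\Sigma_x=M^{-1/2}\sum_u\pi(x,u)\sums_{m\le M}|\widehat F(x,um)| .
\end{equation}

Fix $x$. Let $s_1,s_2$ and $J=J(M)$ be the quantities of Lemma \ref{energy} for the weight $\pi(x,\cdot)$. Collecting the terms with $um\equiv\nu$ gives
$$
\Sigma_x=M^{-1/2}\sums_\nu R_x(\nu)|\widehat F(x,\nu)|,\qquad\|R_x\|_1\le Ms_1,\quad\|R_x\|_2^2=J .
$$
We use Cauchy's inequality, or H\"older's inequality with $\|R_x\|_{4/3}\le\|R_x\|_1^{1/2}\|R_x\|_2^{1/2}$. These give
\begin{equation}\label{two}
\Sigma_x\le(J/M)^{1/2}E,\qquad\Sigma_x\le s_1^{1/2}(J\kappa_x)^{1/4}.
\end{equation}

We choose between them according to the largest term in Lemma \ref{energy}. For the first term we use the first bound in \eqref{two}, and for the second term the second. For the third term we use their geometric mean with weights $3/5$ and $2/5$. In all cases
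$$
\Sigma_x\lesssim s_1\Big(\frac Mq\Big)^{1/2}E+s_1^{1/2}(Ms_2\kappa_x)^{1/4}+s_1^{4/5}\Big(\frac{Ms_2\kappa_x}q\Big)^{1/10}E^{3/5}.
$$
Now $\sum_xs_1\le1$ and $\sum_xs_2=\sigma$. Summing over $x$ by H\"older's inequality, and using \eqref{kappa} and \eqref{chain}, we obtain
$$
E^3\lesssim\frac Nq+\Big(\frac Mq\Big)^{1/2}+(M\sigma)^{1/4}+\Big(\frac{M\sigma}q\Big)^{1/10}.
$$
By Lemma \ref{collide}, $M\sigma\lesssim K^2/q^3$. Taking cube roots proves the theorem. \qed

\section{The off-diagonal estimate}\label{s:end}

\subsection{Proof of Theorem \ref{twisted}}

It remains to prove \eqref{goal}. Put $L=\ell_1\ell_2\le q^{1/5}$.

Suppose first that $N/M\le q^{4/5}$. Then $R\le Lq^{4/5}\le q$. By \eqref{Bdef} and Proposition \ref{shift},
$$
\mathcal B(M,N)\lesssim\sum_{d\mid q}(Ld)^{1/2}(Rq)^{1/4}(q/d)^{1/2}\lesssim L^{3/4}q^{19/20}.
$$

Now suppose that $N/M>q^{4/5}$. Since $n^{-1/2}W_g(n/N)\ll N^{-1/2}e^{-n/N}$, Deligne's bound gives
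$$
\mathcal B(M,N)\lesssim q(M/N)^{1/2}+(MN)^{1/2}.
$$
We may therefore assume $MN\ge q^{19/10}$. We may also restore the terms $\ell_1m=\ell_2n$, at a cost $\lesssim q(M/N)^{1/2}\le q^{3/5}$.

Put $N'=C/N$. Then $MN'\ll q^{6/5}$ and $M\le N'\ll Mq^{1/10}$, so
\begin{equation}\label{ranges}
M\ll q^{3/5},\qquad N'\ll q^{13/20},\qquad M^{1/2}N'\ll q^{37/40}.
\end{equation}
Apply \eqref{reflect} to $L_g(N,\chi)$. Up to a unimodular factor and a negligible error, the sum to be estimated becomes
$$
\frac1q\sum_{m\le q^\epsilon M}\ \sum_{n\le q^\epsilon N'}\alpha_m\beta_n\sums_{\chi\bmod q}\ol{\tau(\chi)}^2\chi(amn).
$$
Here $a=\ell_1\ol{\ell_2N_0}$, $\alpha_m\lesssim M^{-1/2}$ and $\beta_n\lesssim N'^{-1/2}$. Both sequences are supported on units modulo $q$.

By \eqref{orth}, the character sum equals
$$
\sum_{d\mid q}\mu(q/d)\varphi(d)\sums_{\substack{x,y\bmod q\\xy\equiv amn\ (d)}}e_q(-x-y).
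$$
If a prime $p$ divides $(d,q/d)$, the shift $x\mapsto x+q/p$ shows that the inner sum vanishes. Otherwise the inner sum is $\mu(q/d)^2S(a_dm,n;d)$ for some unit $a_d$. So it suffices to show that, for $d\mid q$,
\begin{equation}\label{last}
\frac dq\Big|\sum_{m,n}\alpha_m\beta_nS(a_dm,n;d)\Big|\lesssim q^{19/20}.
\end{equation}

For $d\le q^{9/10}$, Weil's bound gives $\lesssim d^{3/2}(MN')^{1/2}/q\ll q^{19/20}$. For larger $d$, we apply Theorem \ref{bilinear} with modulus $d$ and $K\lesssim q^{6/5}$. After multiplication by $d^2/q$, each of its five terms is largest at $d=q$. By \eqref{ranges}, the left side of \eqref{last} is
$$
\lesssim q\big(q^{-1/20}+q^{-4/75}+q^{-1/15}+q^{-7/60}+q^{-3/40}\big)\ll q^{19/20}.
$$
This proves \eqref{goal} and Theorem \ref{twisted}. \qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{nonvan}}

Let $\chi$ modulo $q$ be induced by the primitive character $\chi^*$ modulo $d$. Let $r$ be the product of the primes dividing $q$ but not $d$. Then
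$$
L(1/2,f,\chi)=L(1/2,f,\chi^*)\prod_{p\mid r}E_{f,p}(\chi^*(p)).
$$
By Cauchy's inequality and Theorem \ref{twisted}, the characters of conductor $d$ contribute $\lesssim d/q$ to $S_{f,g}(q)$. We may thus restrict to $d\ge q^{19/20}$.

Expanding the Euler factors gives twists $\chi^*(\ell_1)\ol{\chi^*(\ell_2)}$ with $\ell_1,\ell_2\mid r^2$ and coefficients $\lesssim(\ell_1\ell_2)^{-1/2}$. After canceling the common factor, the product $L$ of the two twists satisfies $L\le r^2\le(q/d)^2\le d^{1/5}$. Theorem \ref{twisted} applies, and its error terms contribute
$$
\lesssim q^{-1}(q/d)^{1/2}d^{19/20}\le q^{-1/20}.
$$

The sum of $\mathcal D_{f,g}(s)$ over the twists, with their coefficients, is
$$
D^{(q)}(1+2s)\prod_{p\mid r}\int_0^1\frac{E_{f,p}(e(t))\,\ol{E_{g,p}(e(t))}}{E_{f,p}(p^{-s}e(t))\,\ol{E_{g,p}(p^{-\bar s}e(t))}}\,dt .
$$
For $\mathcal D_{g,f}$, the forms $f$ and $g$ are interchanged in $D^{(q)}$ and in the denominator.

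If $f\ne g$, the residue at $s=0$ is therefore
$$
D^{(q)}(1)+\eta\,\ol{D^{(q)}(1)}\prod_{p\mid r}I_p .
$$
If $f=g$, each of the two quotients in the integrand is $1+O(s)$ and has mean $1$. The integral is then $1+O(s^2)$, and the residue is
$$
2r_{-1}(q)\Big\{\log\frac{d\sqrt{N_0}}{2\pi}+\frac{\Gamma'}\Gamma\Big(\frac{k_f}2\Big)\Big\}+2r_0(q).
$$
Both expressions are $\lesssim1$, so we may restore the conductors $d<q^{19/20}$ in the main term.

It remains to average over $d\mid q$ with the weights $\varphi^*(d)/\varphi(q)$. Under these weights the valuations of $d$ at different primes are independent. For $p^\alpha\|q$, the valuation at $p$ is $0$ with probability $1/\varphi(p^\alpha)$, and its mean is $\alpha-1/(p-1)$. The average is thus $H_{f,g}(q)$, which proves Theorem \ref{main}.

For Corollary \ref{nonvan}, note that $\varphi^*(q)\gtrsim q$. If $f=g$, then \eqref{RS} gives $r_{-1}(q)\gtrsim1$ and $r_0(q)/r_{-1}(q)\ll\log\log q$. So the main term of Theorem \ref{twisted} dominates the error term.

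Let $f\ne g$, and put $D=D^{(q)}(1)$, so that $|D|\gtrsim1$. By \eqref{pnt} and Deligne's bound, there is a prime $\ell\asymp\log q$ with $\ell\nmid qN_0$ and $|A(\ell)-B(\ell)|\ge1$. Suppose that all the products of central values vanish. Theorem \ref{twisted} with $(\ell_1,\ell_2)=(1,1)$ and $(\ell,1)$ gives
\begin{gather*}
D+\eta\ol D\lesssim q^{-1/20},\\
\big(\ol{B(\ell)}+O(1/\ell)\big)D+\big(\ol{A(\ell)}+O(1/\ell)\big)\eta\ol D\lesssim q^{-1/20}.
\end{gather*}
Eliminating $\eta\ol D$ yields $D\lesssim q^{-1/20}$, which is false for large $q$. \qed

\begin{thebibliography}{BFKMMS}
\footnotesize

\bibitem[BS]{BS} W. Banks and I. Shparlinski, \emph{Congruences with intervals and arbitrary sets}, arXiv:1907.03943.

\bibitem[BFKMM]{BFKMM} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel and D. Mili\'cevi\'c, \emph{On moments of twisted $L$-functions}, Amer. J. Math. \textbf{139} (2017).

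\bibitem[BFKMMS]{BFKMMS} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel, D. Mili\'cevi\'c and W. Sawin, \emph{The second moment theory of families of $L$-functions}, Mem. Amer. Math. Soc. \textbf{282} (2023).

\bibitem[BH]{BH} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. \textbf{144} (2008).

\bibitem[BM]{BM} V. Blomer and D. Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. \textbf{25} (2015).

\bibitem[BP]{BP} V. Blomer and A. Pascadi, \emph{Bilinear forms with Kloosterman sums via quadratic characters}, arXiv:2607.24311.

\bibitem[GKR]{GKR} P. Gao, R. Khan and G. Ricotta, \emph{The second moment of Dirichlet twists of Hecke $L$-functions}, Acta Arith. \textbf{140} (2009).

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{A large values estimate for Dirichlet polynomials}, J. London Math. Soc. (2) \textbf{20} (1979).

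\bibitem[HL]{HL} J. Hoffstein and M. Lee, \emph{Second moments and simultaneous non-vanishing of $GL(2)$ automorphic $L$-series}, arXiv preprint, August 2013.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[KMS]{KMS} E. Kowalski, Ph. Michel and W. Sawin, \emph{Bilinear forms with Kloosterman sums and applications}, Ann. of Math. (2) \textbf{186} (2017).

\bibitem[MQW]{MQW} D. Mili\'cevi\'c, X. Qin and X. Wu, \emph{Bilinear forms with Kloosterman sums and moments of twisted $L$-functions}, arXiv:2511.07550.

\bibitem[P]{P} A. Pascadi, \emph{Non-abelian amplification and bilinear forms with Kloosterman sums}, arXiv:2511.08445.

\bibitem[Sh]{Sh} I. D. Shkredov, \emph{Modular hyperbolas and bilinear forms of Kloosterman sums}, J. Number Theory \textbf{220} (2021).

\bibitem[St]{St} T. Stefanicki, \emph{Non-vanishing of $L$-functions attached to automorphic representations of $GL(2)$ over $\mathbb Q$}, J. Reine Angew. Math. \textbf{474} (1996).

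\bibitem[Y]{Y} M. P. Young, \emph{The fourth moment of Dirichlet $L$-functions}, Ann. of Math. (2) \textbf{173} (2011).

\end{thebibliography}

\end{document}
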